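# The Behzad–Chartrand–Wall conjecture for large girth, and Aharoni's conjecture for large order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $g_0$ such that every digraph on $n\ge g_0r$ vertices with all in- and out-degrees at least $r$ has a directed cycle of length at most $\lceil n/r\rceil$. This is the exact Caccetta–Häggkvist bound under a two-sided degree condition. It settles the 1970 conjecture of Behzad, Chartrand and Wall for every sufficiently large girth and every degree. We also determine all extremal digraphs. By a separate argument, we prove Aharoni's rainbow strengthening of the Caccetta–Häggkvist conjecture for all $r\ge 2$ and $n\ge Cr^2\log^2r$.

## 1. Introduction

Digraphs have no loops or parallel arcs. A digraph is *$g$-free* if it has no directed cycle of length at most $g$. We write $\delta^+$ and $\delta^-$ for the minimum out- and in-degree. The following three conjectures are successively stronger.

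- **Behzad, Chartrand and Wall [2].** Every $r$-regular $g$-free digraph has at least $gr+1$ vertices.
- **Caccetta and Häggkvist [5].** The same holds whenever $\delta^+\ge r$.
- **Aharoni [1].** Every simple $n$-vertex graph whose edges are coloured with $n$ colours, each used at least $r$ times, has a rainbow cycle of length at most $\lceil n/r\rceil$.

### Previous results

The two digraph conjectures are known for $r\le5$ (Caccetta–Häggkvist, Hamidoune, Hoàng–Reed) and for vertex-transitive digraphs (Hamidoune); see [17]. Shen [14] proved them for $n\ge2r^2-3r+1$, which for fixed $g$ covers only finitely many $r$. Chvátal and Szemerédi [6] found a directed cycle of length at most $n/r+2500$, and Shen [15] reduced the constant to $73$.

The recently announced proof of Seymour's second neighbourhood conjecture [11] gives the case $g=3$ when $\delta^+,\delta^-\ge r$. To my knowledge, there was no $g\ge4$ for which even the regular conjecture was known for all $r$. See [16] for a recent account.

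DeVos et al. [8] proved Aharoni's conjecture for $r=2$. Clinch et al. [7] obtained the bound $4n/9+7$ for $r=3$. Hompe and Huynh [10] obtained $n/r+O(r^5\log^2r)$ in general, and Hao, Lei, Liu and Xu [9] improved this to $n/r+5000$.

### New results

For $r\ge0$, the *circulant* on $\mathbb Z_{gr+1}$ has arcs from $i$ to $i+1,\dots,i+r$. Let $\mathcal E_g$ be the smallest class that contains these circulants and is closed under the following *substitution*. Replace the vertices of a member by disjoint members, all of the same order, and replace each arc by all arcs in that direction between the corresponding parts. Such examples go back to Bondy [4] and Razborov [12]. Every member of $\mathcal E_g$ is $g$-free, strongly connected, and $r$-regular on $gr+1$ vertices for some $r$.

**Theorem 1.** *There is an absolute constant $g_0$ such that, for all $g\ge g_0$ and $r\ge 0$, every nonempty finite $g$-free digraph with $\delta^+,\delta^-\ge r$ has at least $gr+1$ vertices. If equality holds, the digraph belongs to $\mathcal E_g$.*

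**Theorem 2.** *There is an absolute constant $C$ such that Aharoni's conjecture holds whenever $r\ge2$ and $n\ge Cr^2\log^2r$.*

The constant $g_0$ is effective, but I have not computed it. The proof of Theorem 1 uses the in-degree hypothesis, so it does not settle the Caccetta–Häggkvist conjecture with an out-degree condition alone.

For the induction we need an asymmetric form of Theorem 1. Put $\gamma=10^{-5}$.

**Theorem 3.** *For $g\ge g_0$, every nonempty finite $g$-free digraph has at least $1+g\big((1-\gamma)\delta^++\gamma\delta^-\big)$ vertices.*

### Outline

We first show that a nearly extremal digraph is coarsely a circle, and we unroll it into a periodic digraph. If the smallest cut across this digraph has size $r-d$, then one trip round the circle accounts for about $g(r-d)$ vertices. We find the missing vertices in a block just behind the cut, and apply induction to that block.

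The in- and out-degrees of the block are controlled by two different cuts. Induction therefore gives an inequality between the sizes of $g$ consecutive cuts. A potential function shows that this inequality is eventually an equality, which gives both the bound and the extremal structure.

Sections 2–6 prove Theorems 1 and 3. Section 7 is independent of them and proves Theorem 2.

## 2. Set-up

Let $B_t^+(x)$ be the set of vertices at distance at most $t$ from $x$, and let $B_t^-(x)$ be the set at distance at most $t$ to $x$. Both contain $x$.

The only external result used in Sections 2–6 is Shen's theorem [15]: an $n$-vertex digraph with $\delta^+\ge r\ge1$ has a directed cycle of length at most $n/r+73$. A consequence similar to the next lemma is used in [9].

**Lemma 4.** *In a locally finite $g$-free digraph with $\delta^+\ge e\ge0$, we have $|B_t^+(x)|\ge(t-73)e$ for all $x$ and $0\le t\le g$.*

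*Proof.* Assume $t>73$ and $e>0$. Form a digraph on $B_t^+(x)$ in which vertices at distance less than $t$ keep their out-neighbours, and vertices at distance $t$ receive the out-neighbours of $x$. A cycle through a vertex at distance $t$ has length at least $t$. Every other cycle has length more than $g$. Apply Shen's theorem. ∎

Fix a sufficiently large $g$. All implied constants below are absolute. The notation $o(1)$ denotes a quantity bounded in absolute value by a function of $g$ alone that tends to zero.

We prove Theorems 1 and 3 together by induction on the number of vertices. Let $D$ be a $g$-free digraph on $n$ vertices, with $a=\delta^+(D)$ and $b=\delta^-(D)$, and suppose that

$$n\le1+g\big((1-\gamma)a+\gamma b\big).\tag{1}$$

If $b>a$, the reverse of $D$ satisfies (1) strictly. It therefore suffices to assume $a\ge b$ and prove the following:

> Equality holds in (1), and if $a=b$ then $D\in\mathcal E_g$.

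The case $a=0$ is trivial, so let $a\ge1$. Put $\eta=a-b$. Lemma 4 gives $n\ge(g-73)a$, so $n=ga+O(a)$ and $\eta=O(a/g)$. Since $B_t^+(x)\cap B_{g-t}^-(x)=\{x\}$, applying Lemma 4 in both directions gives

$$|B_t^\pm(x)|=ta+O(a)\qquad(0\le t\le g).\tag{2}$$

## 3. Unrolling the digraph

**Lemma 5.** *There are a positive integer $H=O(g^{2/3})$, an infinite $g$-free digraph $G$, an automorphism $\sigma$ of $G$ and a function $p:V(G)\to\mathbb Z$ with the following properties.*

*(a) We have $p(\sigma x)=p(x)+g$ and $D=G/\langle\sigma\rangle$. The quotient map preserves in- and out-degrees.*

*(b) Any $H$ consecutive integers include a value of $p$.*

*(c) For $0\le t\le g$,*

$$H\le p(y)-p(x)\le t-H\ \Longrightarrow\ y\in B_t^+(x)\ \Longrightarrow\ -H\le p(y)-p(x)\le t+H.$$

*Proof.* Call $\mu(X)=|X|/a$ the *measure* of $X$. Put $R=\lfloor g/4\rfloor$ and $h=\lceil g^{2/3}\rceil$. Fix $v\in V(D)$, and define

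$$\tau(z)=\min(\operatorname{dist}(v,z),g),\qquad U_t=\{z:\tau(z)\le t\}.$$

Then $\mu(U_t)=t+O(1)$ for $0\le t\le g$. Let $I(j)$ be the set of $z$ for which $\tau(z)$ is congruent modulo $g$ to one of $j-R+1,\dots,j$.

*Step 1: in-balls are close to the sets $I(j)$.* Define

$$f_y(t)=\mu\big(I(\tau(y))\cap U_t\big)-\mu\big(B_R^-(y)\cap U_t\big).$$

We claim that

$$f_y(t)\ge-O(1),\qquad \mu\big(I(\tau(y))\setminus B_R^-(y)\big)=f_y(\tau(y))+O(1).\tag{3}$$

Let $j=\tau(y)$. If $j\ge R$, then $B_R^-(y)$ has measure $R+O(1)$ and lies in $\{\tau\ge j-R\}$, which gives both statements.

If $j<R$, then $I(j)=U_j\cup\{\tau>g-R+j\}$. The ball $B_R^-(y)$ contains $B_{R-j}^-(v)$. Apart from $v$, this smaller ball lies in $\{\tau>g-R+j\}$, and by (2) it fills that set up to measure $O(1)$. The rest of $B_R^-(y)$ has measure $j+O(1)$. Again (3) follows.

By (2), each $z$ lies in $B_R^-(y)$ for a set of $y$ of measure $R+O(1)$. The same holds with $I(\tau(y))$ in place of $B_R^-(y)$. Double counting gives $a^{-1}\sum_yf_y(t)=O(g)$, and then (3) gives

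$$a^{-1}\sum_y|f_y(t)|=O(g).$$

Call $y$ *good* if $|f_y(t)|\le h$ for every multiple $t$ of $h$ in $[0,g]$. By Markov's inequality, the other vertices have measure $O(g^2/h^2)=O(h)$. Since $|f_y(t)-f_y(t')|\le|t-t'|+O(1)$, it follows from (3) that every good $y$ satisfies $\mu(B_R^-(y)\triangle I(\tau(y)))=O(h)$.

If $y\in B_t^+(x)$ and $t\le R$, then $B_R^-(x)$ and $B_R^-(y)$ both lie in $B_{R+t}^-(y)$. Hence

$$\mu\big(B_R^-(x)\triangle B_R^-(y)\big)\le2t+O(1).\tag{4}$$

By (2), every $x$ reaches a good vertex $y$ within $O(h)$ steps. Choose one, taking $y=x$ if $x$ is good, and set $\varphi(x)=\tau(y)\bmod g$. Then, for every $x$,

$$\mu\big(B_R^-(x)\triangle I(\varphi(x))\big)=O(h).\tag{5}$$

*Step 2: displacement along short paths.* Let $\lambda(x,y)\in(-g/2,g/2]$ be congruent to $\varphi(y)-\varphi(x)$. Suppose $y\in B_t^+(x)$ with $t\le g/8$. We have

$$\mu\big(I(\varphi(x))\triangle I(\varphi(y))\big)=2\min(R,|\lambda(x,y)|)+O(1),$$

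so (4) and (5) give $|\lambda(x,y)|\le t+O(h)$.

Let $K$ be a large constant. The ball $B_{Kh}^+(y)$ meets $B_R^-(x)$ in at most $x$. By (2) and (5), it contains a good vertex $z\notin I(\varphi(x))$. Now $\lambda(x,z)=\lambda(x,y)+\lambda(y,z)$ has absolute value less than $R$, so it must be positive. Therefore

$$-O(h)\le\lambda(x,y)\le t+O(h).\tag{6}$$

*Step 3: the cover.* The vertices of $G$ are the pairs $(x,j)$ with $j\in\mathbb Z$ and $j\equiv\varphi(x)\pmod g$. Each arc $xy$ of $D$ gives the arcs $(x,j)\to(y,j+\lambda(x,y))$. Set $p(x,j)=j$ and $\sigma(x,j)=(x,j+g)$. Then $G$ is $g$-free and (a) holds.

By (6) and induction on length, a walk from $x$ to $y$ of length at most $g/8$ lifts to a walk from $(x,j)$ to $(y,j+\lambda(x,y))$. Splitting a walk of length at most $g$ into at most nine such pieces gives the second implication in (c), with $O(h)$ in place of $H$.

Since $\varphi\equiv\tau$ on good vertices, the preimage under $p$ of an interval of length $t\le2g$ has measure $t+O(h)$. This gives (b) once $H$ is a large multiple of $h$. Together with Lemma 4, it also shows that for $t\le g$ and $x\in V(G)$, the ball $B_t^+(x)$ misses only measure $O(h)$ of $p^{-1}[p(x),p(x)+t]$.

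Finally, take a large constant $K'$, and then let $H$ be a sufficiently large multiple of $h$. If $H\le p(y)-p(x)\le t-H$, then $B_{K'h}^-(y)$ has measure at least $K'h-O(1)$ and lies in $p^{-1}[p(x),p(x)+t-K'h]$. It therefore meets $B_{t-K'h}^+(x)$. This proves the first implication in (c). ∎

From now on, balls are taken in $G$. If $3H\le t\le g-3H$, then $B_t^+(x)$ and $B_{g-t}^-(x)$ project injectively to $D$, and their images share only one vertex. Thus

$$|B_t^+(x)|+|B_{g-t}^-(x)|\le n+1.\tag{7}$$

## 4. Fronts and an asymptotic estimate

### Fronts

A set $A\subseteq V(G)$ is a *front at* $\alpha\in\mathbb Z$ if

$$\{p\le\alpha-H\}\subseteq A\subseteq\{p\le\alpha+H\}.$$

Write $\operatorname{top}A=\max_Ap$ and $F(A)=A\cup N^+(A)$. Every vertex outside a front $A$ has $p>\operatorname{top}A-2H$. Moreover,

$$F^t(A)\text{ is a front at }\operatorname{top}A+t\qquad(5H\le t\le g).\tag{8}$$

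The upper containment in (8) follows from Lemma 5(c). For the lower one, let $p(y)\le\operatorname{top}A+t-H$. If $p(y)\ge\operatorname{top}A+H$, a top vertex of $A$ reaches $y$ within $t$ steps. Otherwise choose $x$ with $3H\le p(y)-p(x)\le4H$. Then $x\in A$ and $y\in B_t^+(x)$.

Define two parameters:

- $\kappa$ is the minimum of $|A'\setminus A|$ over all fronts $A,A'$ with $F(A)\subseteq A'$.
- $k$ is the maximum of $\delta^+(G[X])$ and $\delta^-(G[X])$ over all nonempty finite sets $X$.

Reversing all arcs and negating $p$ preserves Lemma 5, with $\sigma^{-1}$ in place of $\sigma$. The fronts of the reverse are the complements of the fronts of $G$. Hence reversal also preserves $\kappa$ and $k$.

Put $s=12H$ and $T=g-3H$. For $t\ge s$, let

$$A_t(x)=B_t^+(x)\cup\{p\le p(x)+H\}.$$

By Lemma 5(c), this is a front at $p(x)+t$ when $t\le g$, and $A_{t+1}(x)=F(A_t(x))$ for all $t\ge s$. By (8), every $A_t(x)$ is a front. Therefore

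$$c_t(x):=|A_{t+1}(x)\setminus A_t(x)|-\kappa\ge0.$$

**Lemma 6.** *For every nonempty finite set $X$ and every $t\ge0$, some $x\in X$ satisfies $|B_t^+(x)\setminus X|\ge t(a-k)$. The same holds for in-balls, with $b$ in place of $a$.*

*Proof.* Assume $a>k$. By the definition of $k$, we can order $\bigcup_{x\in X}B_t^+(x)$ so that each vertex has at most $k$ out-neighbours before it. Let $x_0$ be the last vertex of $X$, and for $i<t$ let $x_{i+1}$ be the last out-neighbour of $x_i$. Each of the disjoint intervals $(x_i,x_{i+1}]$ contains at least $a-k$ out-neighbours of $x_i$. Take $x=x_0$. ∎

Set

$$d=a-\kappa,\qquad \Delta=n-g\kappa,\qquad w_0=g(|d|+\eta+k).$$

Then (1) reads

$$\Delta\le1+gd-\gamma g\eta.\tag{9}$$

### The case $w_0=0$

Here $a=b$ and $k=0$, so $G$ is acyclic. Let $t=\lfloor g/2\rfloor$. Lemma 6 and (7) give $n\ge ga+1$, so equality holds in (1). It follows that $|B_t^+(x)|=1+ta$ for every $x$, and that the images of $B_t^+(x)$ and $B_{g-t}^-(x)$ cover $D$.

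Consequently, any two vertices whose $p$-values differ by less than $H$ are comparable under reachability. All other pairs are comparable by Lemma 5(b,c). Reachability therefore identifies $V(G)$ with $\mathbb Z$, so that $\sigma x=x+n$ and $x\to x+1$ is always an arc.

Run the proof of Lemma 6 with this order and $X=\{x\}$. The vertices counted there must exhaust $B_t^+(x)\setminus\{x\}$, so $x$ has exactly $a$ out-neighbours. If they were not $x+1,\dots,x+a$, the first omitted vertex would be an uncounted member of $B_2^+(x)$. Hence $D$ is the circulant, as required.

### The case $w_0>0$

Now $w_0\ge g$. Both $a-k$ and $b-k$ equal $\kappa+O(w_0/g)$. Applying Lemma 6 to balls of radius $3H$ in (7) gives

$$|B_T^\pm(x)|\le T\kappa+\Delta+o(w_0).\tag{10}$$

Put $m=\lceil\sqrt{gH}\rceil$, so that $H=o(m)$ and $m=o(g)$.

**Lemma 7.** *Let $u\in X\subseteq V(G)$, and suppose that $p\le p(u)+10H$ on $X$. There is a vertex $x\in X\cap B_m^+(u)$ such that*

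$$|B_t^+(x)\setminus X|\ge t\kappa+\sum_{i=s}^{t-1}c_i(x)-o(w_0)\qquad(s\le t\le T).\tag{11}$$

*If $\delta^+(G[X])\ge e\ge0$, this vertex also satisfies*

$$ge+\sum_{i=s}^{T-1}c_i(x)\le\Delta+o(w_0).\tag{12}$$

*The same statements hold in the reverse of $G$.*

*Proof.* Lemma 6 gives $|B_s^+(u)|\ge s\kappa-o(w_0)$. For $s\le i<T$, the layer $A_{i+1}(u)\setminus A_i(u)$ has at least $\kappa$ vertices. They are at distance exactly $i+1$ from $u$, and they have $p>p(u)+11H$, so they avoid $X$. By (9) and (10),

$$\big|X\cap(B_T^+(u)\setminus B_s^+(u))\big|\le2w_0.$$

Hence some positive multiple $j\le m$ of $s$ satisfies

$$\big|X\cap(B_{j+s}^+(u)\setminus B_j^+(u))\big|\le\frac{2w_0}{\lfloor m/s\rfloor}=o(w_0).$$

Apply Lemma 6 to $X\cap B_j^+(u)$ with radius $s$. The resulting vertex $x$ satisfies $|B_s^+(x)\setminus X|\ge s\kappa-o(w_0)$. Since $p(x)\ge p(u)-H$, the layers $A_{i+1}(x)\setminus A_i(x)$ with $i\ge s$ also avoid $X$. Adding them gives (11).

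Lemma 4 in $G[X]$ gives $|B_T^+(x)\cap X|\ge(T-73)e$. Combining this with (10) and (11) proves (12) with $T-73$ in place of $g$. In particular $e=O(w_0/g)$, so replacing $T-73$ by $g$ costs only $o(w_0)$. The reverse statements have the same proof. ∎

Apply (12), in the appropriate direction, to a finite set attaining $k$. With (9), this gives

$$k+\gamma\eta\le d+o(w_0/g).$$

It follows that $w_0\le(1+1/\gamma)gd+o(w_0)$. Thus $d>0$ and $w_0=O(gd)$. From now on write

$$w=gd.$$

Every $o(w_0)$ term is then $o(w)$.

Next take fronts $A,A'$ attaining $\kappa$. Every vertex of $A$ has at least $a-\kappa=d$ out-neighbours in $A$. Apply (12) with $X=A$ and $e=d$, and compare with (9). We obtain a vertex $x^*$ and the estimates

$$\eta=o(d),\qquad \Delta=(1+o(1))w,\qquad \sum_{i=s}^{T-1}c_i(x^*)=o(w).\tag{13}$$

## 5. The exact inequality

For $t\ge s$ write

$$A_t=A_t(x^*),\qquad L_t=A_{t+1}\setminus A_t,\qquad c_t=|L_t|-\kappa.$$

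For $t>s$, every arc leaving $A_t$ goes from $L_{t-1}$ to $L_t$. Hence

$$\delta^+(G[A_t])\ge d-c_t,\qquad \delta^-(G-A_t)\ge d-\eta-c_{t-1}.\tag{14}$$

Let $q=\lfloor g/10\rfloor$. By (8) and Lemma 5(b), for $t\ge2q$,

$$|p(y)-\operatorname{top}A_t|\le10H\quad\Longrightarrow\quad y\in A_{t+q}\setminus A_{t-q}.\tag{15}$$

Call $t\ge2q$ *quiet* if $\sum_{i=t-q}^{t+q-1}c_i\le w/100$. An arc *enters* a set if its head is in the set and its tail is not.

**Lemma 8.** *Let $t$ be quiet.*

*(i) If $u\in A_t$ and $p(u)\ge\operatorname{top}A_t-10H$, then $B_{2q}^+(u)$ misses at most $w/50$ vertices of $A_{t+q}\setminus A_t$.*

*(ii) If $\min(c_{t-1},c_t)\le d/2$, then no arc enters $A_t$.*

*Proof.* (i) Apply Lemma 7 with $X=A_t$. The set $B_q^+(x)\setminus A_t$ has at least $q\kappa-o(w)$ vertices and lies in $B_{2q}^+(u)$. It also lies in $A_{t+q}\setminus A_t$, which has at most $q\kappa+w/100$ vertices.

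The reverse argument, applied to the complement of $A_t$, gives a dual statement: if $y\notin A_t$ and $p(y)\le\operatorname{top}A_t+8H$, then $B_{2q}^-(y)$ misses at most $w/50$ vertices of $A_t\setminus A_{t-q}$.

(ii) Suppose that $y\to u$ enters $A_t$. Both $p(y)$ and $p(u)$ are within $3H$ of $\operatorname{top}A_t$.

If $c_t\le d/2$, then by (14) and Lemma 4, the out-ball of $u$ of radius $\lfloor g/2\rfloor$ in $G[A_t]$ has at least $w/5$ vertices. By Lemma 5(c) and (15), it lies in $A_t\setminus A_{t-q}$. By the dual statement, it meets $B_{2q}^-(y)$.

If $c_{t-1}\le d/2$, then likewise the in-ball of $y$ of radius $\lfloor g/2\rfloor$ in $G-A_t$ has at least $w/5$ vertices and lies in $A_{t+q}\setminus A_t$. By (i), it meets $B_{2q}^+(u)$.

In either case the arc $yu$ lies on a closed walk of length at most $1+g/2+2q\le g$, a contradiction. ∎

Call $\{jq,\dots,(j+1)q-1\}$ *segment $j$*. For $j\ge1$, let $S_j$ be the sum of the $c_i$ over segment $j$. Put $\varepsilon=\gamma/100$.

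**Lemma 9.** *If $S_j,S_{j+1},S_{j+2},S_{j+3}\le\varepsilon w$, then $S_{j+4}\le11S_j+o(w)$.*

*Proof.* Choose $t$ in segment $j$ with $c_t\le S_j/q$. At most $2\varepsilon g$ indices $i$ in segment $j+2$ have $c_i>d/2$. So we can choose consecutive indices $i,i+1$ in that segment with $c_i,c_{i+1}\le d/2$. Both are quiet.

Apply Lemma 7 to $A_t$ and one of its top vertices, obtaining $x$. By (11), $B_{i-t}^+(x)$ misses at most $w/50$ vertices of $A_i\setminus A_t$, and hence at most $w/50$ vertices of $L_{i-1}$.

We show that $x$ reaches *every* $y\in L_i$ within $i+1-t$ steps. Each in-neighbour of $y$ lies in $L_{i-1}$, in $L_i$, or outside $A_{i+1}$.

- We have $p(y)\ge\operatorname{top}A_{i+1}-4H$. The in-neighbours outside $A_{i+1}$ lie in $A_{i+1+q}$ by (15), and they avoid $B_{2q}^+(y)$. By Lemma 8(i), there are at most $w/50$ of them.
- The out-ball of $y$ of radius $\lfloor g/2\rfloor$ in $G[A_{i+1}]$ has at least $w/5$ vertices and contains no in-neighbour of $y$. It lies in $L_i$, because no arc enters $A_i$. So at most $|L_i|-w/5\le a-w/5$ in-neighbours lie in $L_i$.

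Thus $y$ has at least $w/5-w/50-\eta>w/50$ in-neighbours in $L_{i-1}$. One of them lies in $B_{i-t}^+(x)$, as required.

Since $L_{l+1}\subseteq N^+(L_l)$, we get $L_l\subseteq B_{l+1-t}^+(x)$ for every $l\ge i$. Also $A_{l-t}(x)\subseteq A_l$, by (8). Therefore $L_l\subseteq A_{l+1-t}(x)\setminus A_{l-t}(x)$, which gives $c_l\le c_{l-t}(x)$. Finally, (12) with $e=d-c_t$, together with (13), gives

$$S_{j+4}\le\Delta-g(d-c_t)+o(w)=gc_t+o(w)\le11S_j+o(w).\qquad∎$$

The next lemma applies the induction hypothesis. Its conclusion has no error term.

**Lemma 10.** *Let $t\ge2q$, and suppose that $\sum_{i=t-q}^{t+g+q-1}c_i<\gamma w/2$. Then*

$$\sum_{i=t}^{t+g-1}c_i\le g\big((1-\gamma)c_t+\gamma c_{t+g-1}\big).\tag{16}$$

*If equality holds, then $c_t,c_{t+g-1}\le d/2$ and equality holds in (1).*

*Proof.* If $c_t$ or $c_{t+g-1}$ exceeds $d/2$, the right side exceeds $\gamma w/2$, so (16) is strict.

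Otherwise put $A=A_t$ and $B=\sigma^{-1}A_{t+g}$. Both $t$ and $t+g$ are quiet, so by Lemma 8(ii) no arc enters $A$ or $B$.

Both sets contain $\sigma^{-1}A$, and $A\setminus\sigma^{-1}A$ contains exactly one vertex of each $\sigma$-orbit. Hence

$$|A\setminus B|-|B\setminus A|=n-\sum_{i=t}^{t+g-1}|L_i|=\Delta-\sum_{i=t}^{t+g-1}c_i\ge w/2.\tag{17}$$

We claim that $B\subseteq A$. Otherwise choose $u\in B\setminus A$ with $p(u)$ maximal. Since $p(u)>\operatorname{top}A-2H$, we have $p(u)\ge\operatorname{top}B-2H$ and, by (8), $A\subseteq F^q(B)$. By Lemma 8(i), translated by $\sigma^{-1}$, the vertex $u$ reaches all but $w/50$ vertices of $A\setminus B$. By (17) it reaches at least one of them. This is impossible, because no arc enters $A$.

Let $W_t=A\setminus B$. By (17), $0<|W_t|<n$. No arc enters $B$, so every out-neighbour of a vertex of $W_t$ lies in $W_t\cup L_t$. No arc enters $A$, so every in-neighbour lies in $W_t\cup\sigma^{-1}L_{t+g-1}$. Thus

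$$\delta^+(G[W_t])\ge a-|L_t|,\qquad \delta^-(G[W_t])\ge b-|L_{t+g-1}|.\tag{18}$$

Theorem 3 for $G[W_t]$, followed by (1), gives

$$
\begin{aligned}
n-\sum_{i=t}^{t+g-1}|L_i|=|W_t|
&\ge1+g\big((1-\gamma)(a-|L_t|)+\gamma(b-|L_{t+g-1}|)\big)\\
&\ge n-g\big((1-\gamma)|L_t|+\gamma|L_{t+g-1}|\big).
\end{aligned}\tag{19}
$$

This rearranges to (16). Equality in (16) forces equality throughout (19), and hence in (1). ∎

### Proof of equality in (1)

Define the potential

$$\Phi_t=\sum_{i=0}^{g-2}\Big(1-\gamma-\frac{i+1}{g}\Big)c_{t+i}.$$

Then

$$\Phi_t-\Phi_{t+1}=(1-\gamma)c_t+\gamma c_{t+g-1}-\frac1g\sum_{i=t}^{t+g-1}c_i.$$

So (16) says exactly that $\Phi_{t+1}\le\Phi_t$.

We claim that $S_j\le\varepsilon w$ for every $j\ge1$. By (13), each of $S_1,\dots,S_8$ is $o(w)$. Lemma 9 extends this to $S_1,\dots,S_{20}$. In particular, $\Phi_{2q}=o(w)$.

Suppose that $J>20$ is the first index with $S_J>\varepsilon w$. For $2q\le t\le(J-12)q$, the sum in the hypothesis of Lemma 10 meets at most 14 segments, all before segment $J$. Since $14\varepsilon<\gamma/2$, the lemma applies. Hence $\Phi_{(J-12)q}\le\Phi_{2q}=o(w)$.

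The sum defining $\Phi_{(J-12)q}$ meets at most 11 segments, all before segment $J$. Its coefficients are at least $1/2$ on segment $J-12$, and at least $-\gamma$ everywhere. Therefore

$$S_{J-12}\le22\gamma\varepsilon w+o(w).$$

Three applications of Lemma 9 now give

$$S_J\le11^3\cdot22\gamma\varepsilon w+o(w)<\varepsilon w,$$

because $11^3\cdot22\gamma<0.3$. This contradiction proves the claim.

Lemma 10 therefore applies to every $t\ge2q$, and $\Phi_t$ is nonincreasing from then on. Up to powers of $\sigma$ there are only finitely many fronts, and $A_{t+1}=F(A_t)$. So the sequences $c_t$ and $\Phi_t$ are eventually periodic. A nonincreasing periodic sequence is constant. Thus (16) is an equality for all large $t$, and Lemma 10 gives equality in (1). ∎

## 6. The extremal digraphs

To finish the induction, suppose that $a=b=r$, so $n=gr+1$. We must show that $D\in\mathcal E_g$.

Throughout this section $t$ is sufficiently large. Then equality holds in (16) and (19), we have $c_t\le d/2$, and no arc enters $A_t$.

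**The layers have constant size.** Apply Theorem 3 to the reverse of $G[W_t]$, using (18), and compare with the equality in (19). This gives $|L_{t+g-1}|\ge|L_t|$, so by periodicity these sizes are equal. Equality in (16) now says that $c_t$ is the average of $c_t,\dots,c_{t+g-1}$. Starting at a maximum of the periodic sequence, we see that it is constant. Write $|L_t|=\ell$ and $e=r-\ell$. Then $e=d-c_t>0$.

**The blocks are extremal.** By (18) and (19), $G[W_t]$ has $ge+1<n$ vertices and minimum in- and out-degree at least $e$. By induction it belongs to $\mathcal E_g$, so it is $e$-regular and strongly connected. Each of its vertices must therefore send arcs to all of $L_t$. Since no arc enters $A_t$ or $\sigma^{-1}A_{t+g}$, the set $W_t$ is a strong component of $G$.

**The blocks form a substitution.** The fronts $\sigma^{-j}A_{t+jg}$, for $j\ge0$, are strictly decreasing, so their intersection is empty. Their successive differences $\sigma^{-j}W_{t+jg}$ thus partition $A_t$. Hence every strong component of $G$ is a translate of some $W_{t'}$ with $t'\ge t$.

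Each $L_t$ is a union of strong components, because no arc enters $A_t$ or $A_{t+1}$. It follows that from one strong component to another there are either no arcs or all possible arcs. A component sends no arcs to another translate of itself, since $D$ has no loops. Therefore $D$ is obtained from some digraph $Q$ by substituting members of $\mathcal E_g$ of order $ge+1$.

The digraph $Q$ is $g$-free. Its in- and out-degrees are at least the integer $r'=\ell/(ge+1)$, and its order is

$$\frac{gr+1}{ge+1}=gr'+1<n.$$

By induction $Q\in\mathcal E_g$, and so $D\in\mathcal E_g$. This completes the proof of Theorems 1 and 3. ∎

## 7. Aharoni's conjecture for large order

The notation in this section is independent of the earlier sections. Logarithms are to base 2. We use three published results.

- **Shen [14].** A digraph with $\delta^+\ge r$ and $n\ge2r^2-3r+1$ vertices has a directed cycle of length at most $\lceil n/r\rceil$.
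- **Seymour [13], in a slightly weakened form.** Let $r\ge2$. If every fractional packing of directed cycles, with vertex capacities 1, has value at most $r$, then some set of $O(r\log^2r)$ vertices meets all directed cycles.
- **Bollobás and Szemerédi [3].** For $v\ge4$ and $j\ge2$, a graph with $v$ vertices and $v+j$ edges has a cycle of length at most $\frac{2(v+j)}{3j}(\log j+\log\log j+4)$.

The idea of deleting vertices that are not centres of monochromatic stars comes from [7, 8, 10].

*Proof of Theorem 2.* Delete edges so that every colour class has exactly $r$ edges. Let $V$ be the vertex set, and let $N$ be the set of vertices that are not the centre of any colour class forming a star. Thus no vertex of $N$ meets all the edges of a colour class.

At each $v\notin N$, choose one star class centred at $v$ and orient its edges away from $v$. Since $r\ge2$, different vertices choose different colours. Every directed cycle of the resulting digraph $D$ is therefore rainbow. If $N=\emptyset$, Shen's theorem finishes the proof.

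Assume that $N\ne\emptyset$ and that every rainbow cycle has length more than $n/r$. Then every fractional packing of directed cycles in $D$ has value at most $r$. Let $S$ be a set of $O(r\log^2r)$ vertices meeting all directed cycles. Put $Q=N\cup S$ and $M=|Q|$, so $D-Q$ is acyclic. Exactly $M$ colours are not chosen at vertices outside $Q$. Call these colours *free*.

**Step 1: $M=O(r\log^2r)$.** By the Bollobás–Szemerédi theorem, there is an integer $j=O(r\log r)$ such that every graph with at most $n$ edges, and with at least $j$ more edges than vertices, has a cycle of length at most $n/r$. It suffices to rule out $|N|\ge\max(|S|,80j)$.

Suppose this inequality holds, so that $M\le2|N|$. Let $Z$ be a uniformly random $2j$-subset of $N$, and put $\rho=2j/|N|$.

From each free colour choose two disjoint edges, or a triangle, or two edges of a star whose centre is outside $N$. One of these choices is always possible. The chosen edges span at most four vertices, and $Z$ can meet all of them only if it contains two of those vertices. This has probability at most $6\rho^2$.

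From each endpoint of a chosen edge that lies outside $Q$, follow a directed path to a sink of $D-Q$. Let $P$ be the set of vertices visited. All but at most $4M$ vertices of $P$ have an out-neighbour in $P$. Each remaining vertex has $r\ge2$ out-neighbours in $Q$, and they all lie in $Z$ with probability at most $\rho^2$.

Consider the $|P|+M$ colours that are free or chosen at a vertex of $P$. The expected number of them with no edge inside $(P\cup Q)\setminus Z$ is at most

$$10M\rho^2\le80j^2/|N|\le j.$$

So, for some $Z$, there is a rainbow subgraph with $|P|+M-2j$ vertices and at least $|P|+M-j$ edges. It contains a cycle of length at most $n/r$, a contradiction.

**Step 2: a small rainbow subgraph avoiding a vertex.** Fix $z\in N$, and choose one edge of each free colour that avoids $z$. Let $Y$ be the set of their endpoints outside $Q$, so $|Y|\le2M$.

Order $V\setminus Q$ so that all arcs of $D-Q$ go forward. We scan this order and build a new set $P$. Each vertex of $P$ will *select* an out-neighbour, and is *waiting* until it does so.

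When we reach $u$, we add it to $P$ if at least one of the following holds:

- $u\in Y$;
- $u$ is an out-neighbour of two waiting vertices;
- $u$ is the last out-neighbour in $V\setminus Q$ of a waiting vertex.

If $u$ is added, all its waiting in-neighbours select it. Then $u$ immediately selects an out-neighbour in $Q\setminus\{z\}$ if it has one, and otherwise it waits. A waiting vertex has at least $r-1\ge1$ out-neighbours in $V\setminus Q$, so it eventually selects one.

Call a vertex of $P$ a *junction* if it lies in $Y$ or is selected at least twice. The selected arcs within $P$ form a forest directed towards its roots, and every unselected vertex of this forest lies in $Y$. So there are at most $2|Y|\le4M$ junctions.

Call a vertex *ordinary* if it selects a non-junction vertex of $P$. Each non-junction is selected exactly once, so all but at most $4M$ vertices of $P$ are ordinary.

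An ordinary vertex waits until its last out-neighbour is scanned. Two ordinary vertices therefore have no common out-neighbour other than $z$, since both would have selected it. If $K$ ordinary vertices have $z$ as an out-neighbour, then counting out-neighbours gives

$$|P|\le\frac{n+K}{r}+4M.\tag{20}$$

**Step 3: two short cycles.** The selected arcs and the chosen free edges form a rainbow graph with $|P|+M$ edges on the $|P|+M-1$ vertices of $(P\cup Q)\setminus\{z\}$. Such a graph contains two edge-disjoint cycles or a theta graph. Hence it has a cycle using at most two thirds of its edges. By (20),

$$\frac nr<\frac23\Big(\frac{n+K}{r}+5M\Big).\tag{21}$$

Now let the $K$ ordinary in-neighbours of $z$ select $z$ instead. This gives a rainbow graph on $P\cup Q$ with as many edges as vertices. It has a cycle, and that cycle uses at most two of the $K$ edges at $z$. Thus

$$\frac nr<|P|+M-K+2\le\frac{n+K}{r}+5M-K+2.$$

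It follows that $K/r\le K(1-1/r)<5M+2\le7M$. Substituting this in (21) gives $n/r<24M$. By Step 1, $n=O(r^2\log^2r)$, which is a contradiction when $C$ is large enough. ∎
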